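\documentclass{amsart}
\usepackage{amsfonts, amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\at}{at}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Holomorphic atlases with $n+1$ charts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

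A complex manifold of dimension $n$ is glued together from open subsets of $\C^n$, and one of the first things to ask about it is how many are needed. Dimension theory gives an upper bound. A manifold of real dimension $m$ is covered by $m+1$ families of arbitrarily small disjoint open sets~\cite{Ost65}, and the union of each family is a chart, so $2n+1$ holomorphic charts suffice. Forn\ae ss and Stout showed that finitely many polydiscs also suffice~\cite{FSt77}. In the other direction, the first Chern class shows that $\CP^n$ needs $n+1$ charts. The same gap between $n+1$ and $2n+1$ appears in the work of Rudyak and Schlenk on Darboux atlases~\cite{RS07}; see~\cite{CKS09} for the contact case. Smooth topology points to the smaller number, since a closed $2n$-manifold splits into $n+1$ one-handlebodies~\cite{GK16,RT20}. In real dimension four these decompositions have been adapted to complex and symplectic geometry~\cite{LM22,LMS21}, but the adapted versions do not put holomorphic coordinates on the pieces. We know of no general bound in the literature that improves on $2n+1$.

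Here we close this gap for holomorphic atlases, with no K\"ahler or algebraic hypothesis.

\begin{definition}
A \textbf{chart} of a complex $n$-manifold $X$ is an open set $U\subset X$ that admits an injective holomorphic map $U\to\C^n$. The \textbf{atlas number} $\at(X)$ is the least number of charts that cover $X$.
\end{definition}

The definition allows a chart to be disconnected, but our charts can be taken connected. The main result is the following.

\begin{theorem*}
Every compact connected complex manifold of dimension $n$ is the union of $n+1$ open sets, each biholomorphic to a bounded connected open subset of $\C^n$.
\end{theorem*}

The bound is attained in every dimension, and it determines the atlas number of many manifolds.

\begin{theorem*}
If $X$ is a compact complex $n$-manifold with $c_1(X)^n\neq 0$, then $\at(X)=n+1$. A compact connected complex surface has $\at(X)=3$ unless its Euler characteristic and signature both vanish.
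\end{theorem*}

This covers all Fano manifolds, all manifolds with ample canonical bundle, and all K3 surfaces. The proof also shows that a holomorphic vector bundle over a compact complex $n$-manifold is holomorphically trivial on each member of some cover by $n+1$ charts (Theorem~\ref{thm:cover}).

We begin with a cover by $n+1$ one-handlebodies. These embed smoothly in $\C^n$, compatibly with the complex structure up to homotopy. Eliashberg's handle attachments~\cite{Eli90} and Mergelyan approximation make such an embedding holomorphic near handles of index at most $n$, following the scheme of Forstneri\v{c} and Slapar~\cite{FSl07} and Cieliebak and Eliashberg~\cite{CE12}. However, they do so only on a very thin set, and thin sets no longer cover. Our solution is to treat one member of the cover at a time, and to let the other $n$ members take over what is lost. We cut the chosen member into small handles and keep only those of index at most $n$. There are exactly $n$ remaining indices, and we give the handles of each one to a different member of the cover. A chart stays a chart when small disjoint sets are added to it, so no step undoes an earlier one. This absorption of small sets is modeled on the union theorem for asymptotic dimension~\cite{BD01}.

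In complex dimension two, a $2$-handle cannot always be attached in Eliashberg's way. As in~\cite{For92,Gom98}, we get around this by making its core more complicated. This does no harm, since all we need to know about the core is how it links the neighboring handles.

\begin{remark}
We control neither the topology nor the convexity of the charts. In particular, we do not prove that they can be chosen pseudoconvex or contractible.
\end{remark}

Section~\ref{s:formal} introduces formal charts and states the results on totally real handles that we use. Section~\ref{s:extend} extends a holomorphic chart over a handle. Section~\ref{s:thin} builds a chart whose complement is covered by $n$ families of small sets. Section~\ref{s:atlas} proves the theorems above, and Section~\ref{s:questions} lists some questions.

\section{Formal charts and totally real handles}\label{s:formal}

Until Section~\ref{s:atlas}, $(X,J)$ is a complex manifold of dimension $n\geq 2$ with a complete Riemannian metric.

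\subsection{Formal charts}

\begin{definition}
A \textbf{formal chart} is an open set $U\subset X$, together with a smooth embedding $f:U\to\C^n$ and a path $A_s:TU\to\C^n$, $s\in[0,1]$, of fiberwise real linear isomorphisms, such that $A_0=df$ and $A_1$ is complex linear. It is \textbf{holomorphic near} a subset $S$ if $A_s=df$ for all $s$ on a neighborhood of $S$.
\end{definition}

In the last case $f$ is holomorphic near $S$, because $df=A_1$ there. Every chart is a formal chart, and an open subset of a (formal) chart is a (formal) chart. So is a finite disjoint union of (formal) charts with bounded images, since we can translate the images apart.

We use the handle decomposition associated to a smooth triangulation, which has one $k$-handle for each $k$-simplex. Handles of the same index are disjoint. Two handles of different index meet, if at all, in a codimension one disc in the boundary of each. The handles of a finite subcomplex form a compact neighborhood of it. The \emph{mesh} is the largest diameter of a handle, and it can be made as small as we like. We smooth corners without comment.

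\begin{lemma}\label{l:formalcover}
Every compact subset of $X$ is covered by $n+1$ formal charts, each homotopy equivalent to a finite graph.
\end{lemma}

\begin{proof}
Take a finite subcomplex containing the compact set. For $j=0,\dots,n$, let $U_j$ be an open collared neighborhood of the union of its handles of index $2j$ and $2j+1$. This union consists of balls glued along disjoint boundary discs, so each component is an oriented one-handlebody. Hence there is an orientation preserving embedding $f:U_j\to\C^n$. Since $U_j$ is homotopy equivalent to a graph and $GL^+(2n,\R)/GL(n,\C)$ is connected and simply connected, $df$ is homotopic to a complex linear isomorphism.
\end{proof}

\subsection{Totally real handles}

A \textbf{Stein domain} $W\subset X$ is a compact regular sublevel set of a strictly plurisubharmonic function defined near $W$. It may be disconnected or empty. A \textbf{Stein compact} is a compact set with a basis of Stein neighborhoods. A compact submanifold $L$ is \textbf{attached} to $W$ if $L\cap W=\partial L\subset\partial W$ and $L$ is transverse to $\partial W$. It is attached \textbf{orthogonally} if also $J(T_pL)\subset T_p\partial W$ for $p\in\partial L$. In that case $\partial L$ is isotropic for the contact structure on $\partial W$.

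We need four known results. The first also applies to finitely many disjoint discs at once.

\begin{theorem}[{\cite{Eli90}, \cite[Chapters 7 and 8]{CE12}}]\label{thm:eli}
Let $\Delta$ be a $k$-disc attached to a Stein domain $W$, where $k\leq n$.
\begin{enumerate}
\item If $(k,n)\neq(2,2)$, there is a $C^0$-small isotopy of $\Delta$, through attached discs, to a totally real and orthogonally attached disc.
\item If $\Delta$ is totally real and orthogonally attached, then every neighborhood of $W\cup\Delta$ contains a Stein domain that is obtained from $W$ by attaching a $k$-handle with core $\Delta$, and that agrees with $W$ outside a prescribed neighborhood of $\Delta$. In particular $W\cup\Delta$ is a Stein compact.
\end{enumerate}
\end{theorem}

A \emph{formal totally real embedding} of $L$ in $\C^n$ is an embedding $g$ together with a path $B_s:TL\to\C^n$ of monomorphisms, such that $B_0=dg$ and $B_1$ has totally real image. It is \emph{genuine} where the path is constant.

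\begin{theorem}[{\cite[\S 2.4.5]{Gro86}, see also \cite{EM02}, \cite[Chapter 7]{CE12}}]\label{thm:gromov}
Let $(g,B_s)$ be a formal totally real embedding of a compact manifold $L$ in $\C^n$ which is genuine near $\partial L$. Then it is joined to a genuine one by a path $(g_t,B_{t,s})$ of formal totally real embeddings which is constant near $\partial L$, with every $g_t$ arbitrarily $C^0$-close to $g$.
\end{theorem}

\begin{theorem}[{\cite{MOW11}, \cite[Theorem 3.8.1]{For17}, \cite[Theorem 20]{FFW20}}]\label{thm:mergelyan}
Let $L$ be a totally real submanifold attached to a Stein domain $W$, and suppose that $S=W\cup L$ is a Stein compact. Let $f$ be a smooth map from a neighborhood of $S$ to $\C^n$, holomorphic near $W$, with $df$ complex linear at the points of $L$. Then the $1$-jet of $f$ is approximated uniformly on $S$ by the $1$-jets of maps holomorphic near $S$.
\end{theorem}

Finally, let $n=2$ and let $L$ be a compact connected oriented surface, orthogonally attached to $W$. Then $L$ is totally real near its boundary, which is Legendrian. Let $I_+(L)$ and $I_-(L)$ be the algebraic counts of its positive and negative complex points. Lai's formulas give
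\begin{equation}\label{eq:lai}
I_\pm(L)=\tfrac12\big(\chi(L)+e(L)\pm c(L)\big).
\end{equation}
Here $e(L)$ is the normal Euler number relative to the contact framing of $\partial L$, and $c(L)$ is the Chern number of $TX|_L$ relative to the trivialization given by $TL|_{\partial L}$.

\begin{theorem}[Eliashberg--Harlamov; see \cite{For92}]\label{thm:cancel}
If $I_+(L)=I_-(L)=0$, then a $C^0$-small isotopy, fixed near $\partial L$, makes $L$ totally real.
\end{theorem}

\section{Extending a chart over a handle}\label{s:extend}

\subsection{The extension lemma}

We need to make an embedding holomorphic near one more handle while keeping it injective and keeping its formal data on the handles still to come.

\begin{lemma}\label{l:extend}
Let $(U,f,A_s)$ be a formal chart which is holomorphic near a Stein domain $W\subset U$. Let $L\subset U$ be a totally real submanifold attached to $W$ such that $S=W\cup L$ is a Stein compact. Then every relatively compact open subset of $U$ containing $S$ carries a formal chart which is holomorphic near $S$.
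\end{lemma}

\begin{proof}
\emph{Step 1: we make $A_s|_{TL}$ independent of $s$.} A complex linear isomorphism preserves total reality, so $(f|_L,A_s|_{TL})$ is a formal totally real embedding, genuine near $\partial L$. Let $(g_t,B_{t,s})$ be the path from Theorem~\ref{thm:gromov}. Since $g_t$ is fixed near $\partial L$ and $C^0$-close to $f|_L$, it extends to an isotopy of $\C^n$ supported away from $f(W)$. Let $f_t$ be the composition of $f$ with this isotopy.

Restriction to $TL$ is a fibration from real isomorphisms to monomorphisms, and also from complex isomorphisms to totally real monomorphisms. We use the second fibration to lift $B_{t,1}$, and then the first to lift all of $B_{t,s}$. This gives isomorphisms $A_{t,s}:TX|_L\to\C^n$, unchanged near $\partial L$, such that $A_{0,s}=A_s$, $A_{t,0}=df_t$ and $A_{t,1}$ is complex linear. By homotopy extension they come from formal charts $(U,f_t,A_{t,s})$ which are holomorphic near $W$. Replace the given formal chart by the one at $t=1$.

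\emph{Step 2: we make $A_s=df$ at all points of $S$.} The automorphisms $(df)^{-1}A_\sigma$ of $TX|_L$ are the identity on $TL$ and near $\partial L$. By the tubular neighborhood theorem, they are the derivatives along $L$ of an isotopy $\psi_\sigma$ of $U$ which fixes $L$ and has compact support disjoint from $W$. Equip $f\circ\psi_\sigma$ with the path $s\mapsto A_{\sigma+s(1-\sigma)}$ along $L$, and extend over $U$ as in Step 1. At $\sigma=1$ the path is constant along $L$. We use this formal chart from now on, so $df$ is complex linear along $L$.

\emph{Step 3: approximation.} Given $\delta>0$, Theorem~\ref{thm:mergelyan} provides a map $F$, holomorphic near $S$, whose $1$-jet on $S$ is $\delta$-close to that of $f$. Since $L$ is transverse to $\partial W$, nearby points of $S$ are joined in $S$ by paths of length comparable to their distance. So Whitney's extension theorem gives a compactly supported $C^1$ map $u$ with the same $1$-jet on $S$ as $F-f$, and with $\|u\|_{C^1}\leq C\delta$ for a constant $C$ independent of $F$.

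The map $v=F-f-u$ vanishes to first order on $S$. Let $\rho_t$ be a cutoff function equal to $1$ near $S$, supported within distance $t$ of $S$, with $|d\rho_t|=O(1/t)$. Then $\|\rho_tv\|_{C^1}\to0$ as $t\to0$. Put $f'=f+u+\rho_tv$ and smooth it away from $S$. This map equals $F$ near $S$. For small $\delta$ and $t$ it is $C^1$-close to $f$, so it embeds the given relatively compact set.

On a small neighborhood of $S$, every $A_s$ is close to $df'$ and $df'$ is complex linear. Linear interpolation therefore deforms $A_s$ to a path which starts at $df'$, ends at a complex linear isomorphism, and equals $df'$ near $S$.
\end{proof}

\subsection{Two-handles in complex surfaces}

For a $k$-handle $H=D^k\times D^{2n-k}$, write $\partial_+H=D^k\times\partial D^{2n-k}$. The next lemma replaces Theorem~\ref{thm:eli} in the one case which that theorem excludes.

\begin{lemma}\label{l:surface}
Let $n=2$, and let finitely many disjoint $2$-handles in $X$ be attached to a Stein domain $W$. For each handle $H$ there is a connected oriented totally real surface $L_H\subset H\setminus\partial_+H$, orthogonally attached to $W$, whose boundary is isotopic to the attaching circle within the attaching region. These surfaces can be chosen so that $W\cup\bigcup_HL_H$ is a Stein compact.
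\end{lemma}

\begin{proof}
The construction takes place near each handle separately, so we describe it for one. After a small isotopy, the core $L$ of $H$ is attached orthogonally along a Legendrian circle. Taking the connected sum with a trivial torus in a small ball lowers $\chi(L)$ by $2$ and leaves $e(L)$ and $c(L)$ unchanged. By~\eqref{eq:lai} it lowers both $I_+$ and $I_-$ by $1$. Stabilizing the Legendrian boundary raises $e(L)$ by $1$ and changes $c(L)$ by $\pm1$, with the sign at our disposal. So it raises either chosen index by $1$ and fixes the other. Add tori until both indices are nonpositive, then stabilize until both vanish. Theorem~\ref{thm:cancel} now makes $L$ totally real. All of this happens in $H\setminus\partial_+H$.

It remains to find Stein neighborhoods of $W\cup L$, which we do by reduction to the case of a disc. Choose a collar $S^1\times[0,4]$ of $\partial L=S^1\times\{0\}$. After a $C^1$-small perturbation, $L$ is real analytic near $S^1\times[1,4]$. By complexification, a neighborhood of this annulus in $X$ is biholomorphic to a neighborhood of an annulus in $\R^2\subset\C^2$. Use this identification to glue a neighborhood of a disc in $\R^2$ to a neighborhood of $W\cup(S^1\times[0,4])$. In the resulting complex surface, the collar closes up to a totally real disc $\Delta$. By Theorem~\ref{thm:eli}, $W\cup\Delta$ has arbitrarily thin pseudoconvex neighborhoods $D'$.

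Let $d$ be the squared distance to $L$, which is strictly plurisubharmonic near $L$. We say that a point near $L$ lies \emph{over} its image under a tubular projection. Let $\rho$ be a cutoff function which equals $1$ over $S^1\times[0,2]$ and $0$ over $L\setminus(S^1\times[0,3))$. For small $a,b>0$, the tube $T=\{d<a\rho+b\}$ is a sublevel set of a plurisubharmonic function. Fix $a$. Choose $D'$ so thin that $D'\subset T$ over $S^1\times[1,2]$ for every $b$, and then choose $b$ so small that $T\subset D'$ over $S^1\times[3,4]$. Define $D$ to be
\begin{itemize}
\item $D'$ near $W$ and over $S^1\times[0,2]$,
\item $D'\cap T$ over $S^1\times[1,4]$, and
\item $T$ over $L\setminus(S^1\times[0,3))$.
\end{itemize}
These definitions agree on overlaps. They give an arbitrarily small, locally pseudoconvex neighborhood of $W\cup L$.

Finally, there is a strictly plurisubharmonic function near $W\cup L$. To get one, extend such a function $\phi$ from a neighborhood of $W$, and add $C\kappa d$, where $C$ is large and $\kappa\geq0$ is a cutoff function which vanishes near $W$ and equals $1$ wherever $\phi$ fails to be strictly plurisubharmonic on $L$. A relatively compact, locally pseudoconvex open set in a manifold with a strictly plurisubharmonic function is Stein~\cite{Ele75}. So $D$ is Stein.
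\end{proof}

\section{Charts with small complement}\label{s:thin}

\begin{definition}
An \textbf{$\varepsilon$-family} is a finite collection of pairwise disjoint open subsets of $X$, each of diameter less than $\varepsilon$.
\end{definition}

Covering an open subset of $X$ by $\varepsilon$-families takes $2n+1$ of them when $\varepsilon$ is small. Inside a formal chart, a single holomorphic chart can do the work of $n+1$ of these.

\begin{proposition}\label{prop:thin}
Let $U$ be a formal chart, $R\subset U$ a compact set, and $\varepsilon>0$. Then there are a Stein chart $\Omega\subset U$ and $\varepsilon$-families $\cS_1,\dots,\cS_n$ such that $R$ is covered by $\Omega$ and the members of $\cS_1,\dots,\cS_n$.
\end{proposition}

\begin{proof}
Choose $\eta>0$ so that the closed $4\eta$-neighborhood of $R$ lies in $U$. Whenever Lemma~\ref{l:extend} shrinks $U$, we keep this neighborhood inside it. Choose $\mu>0$ with $4\cdot5^n\mu<\min\{\varepsilon,\eta\}$. From a fine triangulation we get a compact handlebody $M$ of mesh less than $\mu$, which contains the $\eta$-neighborhood of $R$ and lies in its $2\eta$-neighborhood. Let $N_k$ be the union of the handles of index at most $k$, with $N_{-1}=\emptyset$.

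\emph{Handles of index less than $n$.} For $k=0,\dots,n-1$ in turn, we move the handlebody by a diffeomorphism of $X$ and change the formal chart, so that $N_k$ becomes a Stein domain near which the formal chart is holomorphic. Suppose that this has been done for $W=N_{k-1}$ and that the mesh is less than $5^k\mu$.

By Theorem~\ref{thm:eli}(1), we can choose the cores of the $k$-handles to be totally real and orthogonally attached. The isotopy is $C^0$-small, so it changes only the product structure on each handle. Let $L$ be the union of the cores. By Theorem~\ref{thm:eli}(2) and Lemma~\ref{l:extend}, we may assume that the formal chart is holomorphic near $W\cup L$. Inside the set where it is holomorphic, Theorem~\ref{thm:eli}(2) gives a Stein domain $W'$ obtained from $W$ by attaching thin handles with cores $L$. (For $k=0$, the set $L$ is finite and $W'$ is a union of small round balls.)

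By uniqueness of tubular neighborhoods, there is a diffeomorphism of $X$ that carries $N_k$ onto $W'$ and is supported in disjoint neighborhoods of the $k$-handles of diameter less than $2\cdot5^k\mu$. Apply it to the whole handlebody. It moves points by less than $2\cdot5^k\mu$, so the new mesh is less than $5^{k+1}\mu$. This completes the inductive step.

At the end, the mesh and the total displacement of any point are both less than $5^n\mu$. So the handlebody stays in the $3\eta$-neighborhood of $R$ throughout, and every handle that meets $R$ lies in $\Int M$.

\emph{Handles of index $n$.} Now let $W=N_{n-1}$. If $n\geq3$, choose a totally real, orthogonally attached core $L_H$ for each $n$-handle $H$, as above. If $n=2$, let $L_H$ be the surface from Lemma~\ref{l:surface}. In both cases
\[
S=W\cup\bigcup_HL_H
\]
is a Stein compact. By Lemma~\ref{l:extend}, some Stein neighborhood $\Omega\subset U$ of $S$ is a chart.

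Each $H\setminus L_H$ retracts onto $\partial_+H$. For $n\geq3$ this is radial projection away from the core. For $n=2$, the solid torus $\partial_+H$ is a $K(\Z,1)$, so a retraction exists if the generator of $H^1(\partial_+H;\Z)$ extends over $H\setminus L_H$. The linking number with the oriented surface $L_H$ in the ball $H$ is such an extension. Together with the identity outside the $n$-handles, these retractions define a continuous map
\[
r:X\setminus S\to X
\]
that moves points by less than $5^n\mu$. If $x\in R\setminus S$, then either $r(x)=x\notin N_n$ or $r(x)\in\partial N_n\cap\Int M$. In both cases $r(x)$ lies in a handle of index greater than $n$.

\emph{Handles of index greater than $n$.} For $j=1,\dots,n$, choose pairwise disjoint open neighborhoods of the handles of index $n+j$, each of diameter less than $2\cdot5^n\mu$. Let $\cS_j$ consist of their preimages under $r$. These preimages are open and pairwise disjoint, and have diameter less than $4\cdot5^n\mu<\varepsilon$. By the previous paragraph, the families $\cS_j$ cover $R\setminus S$, and $\Omega$ covers $S$.
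\end{proof}

\section{Atlases with $n+1$ charts}\label{s:atlas}

\subsection{Replacing one formal chart at a time}

\begin{theorem}\label{thm:cover}
Let $X$ be a complex manifold of dimension $n\geq1$, let $C\subset X$ be compact, and let $E\to X$ be a holomorphic vector bundle. Then $C$ is covered by $n+1$ charts, over each of which $E$ is holomorphically trivial.
\end{theorem}

\begin{proof}
If $n=1$, then $C$ is covered by two planar open sets with no compact component. These are charts by Koebe's uniformization theorem, and holomorphic vector bundles over open Riemann surfaces are trivial. So assume $n\geq2$.

Call an open set \emph{fair} if it is a formal chart over which $E$ is topologically trivial, and \emph{good} if it is a chart over which $E$ is holomorphically trivial. Good sets are fair. By Lemma~\ref{l:formalcover}, $C$ is covered by fair sets $U_0,\dots,U_n$. It is enough to show that, for any $i$, we can change the cover so that $U_i$ becomes good, while every other member stays fair and stays good if it was good.

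Choose open sets $V_j\Subset V_j'\Subset U_j$ such that $V_0,\dots,V_n$ still cover $C$. Then
\[
R=C\setminus\bigcup_{j\neq i}V_j
\]
is a compact subset of $U_i$. Choose $\varepsilon>0$ so that every set of diameter less than $\varepsilon$ has two properties:
\begin{itemize}
\item if it meets $V_j$, it lies in $V_j'$;
\item if it meets $C$, it lies in a bounded coordinate ball over which $E$ is holomorphically trivial.
\end{itemize}
Apply Proposition~\ref{prop:thin} to $R\subset U_i$. We get a Stein chart $\Omega$ and $n$ families, which we now label $\cS_j$ for $j\neq i$. Discard the members which miss $R$. Define
\[
U_i'=\Omega,\qquad U_j'=V_j\cup\bigcup_{O\in\cS_j}O\quad\text{for } j\neq i.
\]
These sets cover $C$. Since $\Omega\subset U_i$, the bundle $E$ is topologically trivial over the Stein manifold $\Omega$. It is then holomorphically trivial by Grauert's Oka principle~\cite{Gra58}, so $U_i'$ is good.

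For $j\neq i$, let $G_j$ be the union of $V_j$ with the members of $\cS_j$ that meet $V_j$. Then $G_j\subset V_j'\Subset U_j$. Every other member of $\cS_j$ is disjoint from $V_j$ and from the rest of $\cS_j$, and hence from $G_j$. So $U_j'$ is the disjoint union of a relatively compact subset of $U_j$ and finitely many subsets of bounded coordinate balls over which $E$ is trivial. It follows that $U_j'$ is fair, and that it is good if $U_j$ is.
\end{proof}

\subsection{Connected charts}

To join the components of a chart we first have to be able to reach them all from outside. Below, a \emph{region} is a compact smooth codimension zero submanifold of $X$ which is contained in a chart. Note that a finite disjoint union of regions is a region.

\begin{lemma}\label{l:drill}
A compact connected complex manifold $X$ of dimension $n\geq2$ is covered by the interiors of regions $K_0,\dots,K_n$ such that each $X\setminus K_j$ is connected.
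\end{lemma}

\begin{proof}
Shrinking the charts of Theorem~\ref{thm:cover} gives regions $K_0,\dots,K_n$ whose interiors cover $X$. Fix $j$. Choose a finite union $\gamma$ of disjoint properly embedded arcs in $K_j$ so that removing a thin tube around $\gamma$ from $K_j$ makes its complement connected. We cover $\gamma$ using two other regions $K_a$ and $K_b$.

We may assume that $\gamma$ is transverse to $\partial K_a$ and $\partial K_b$ and misses $\partial K_a\cap\partial K_b$. Choose a finite set $\Phi\subset\gamma\setminus\partial K_b$ which contains $\gamma\cap\partial K_a$ and cuts $\gamma$ into arcs lying in coordinate balls. Add to $K_b$ a small ball, disjoint from $K_b$, around each point of $\Phi\setminus K_b$. Now $\gamma\setminus\Int K_b$ consists of finitely many closed arcs that miss $\Phi$, so each is either inside $\Int K_a$ or disjoint from $K_a$. Add to $K_a$ thin disjoint balls around the arcs of the second kind. Then $\gamma\subset\Int K_a\cup\Int K_b$, and we can remove a thin tube around $\gamma$ from $K_j$ without destroying the cover.

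The regions $K_a$ and $K_b$ have only gained disjoint balls, which cannot disconnect their complements. So we can do this for $j=0,\dots,n$ in turn.
\end{proof}

The next lemma is in the spirit of the Forn\ae ss--Stout construction for joining polydiscs~\cite{FSt77}. Our regions need not be pseudoconvex, so we do the approximation in an auxiliary manifold.

\begin{lemma}\label{l:join}
Let $n\geq2$. A region $K$ with connected complement in a connected complex $n$-manifold $X$ is contained in a connected region.
\end{lemma}

\begin{proof}
It suffices to join two components $C_1$ and $C_2$ of $K$ by a thin tube in $X\setminus K$, since the complement stays connected. Let $F_i$ be a holomorphic embedding of a neighborhood of $C_i$ in $\C^n$. After rescaling, $F_i(C_i)$ lies in the closed unit ball $\overline\B$ and contains a point $p_i$ of its boundary. Choose an arc $\gamma$ from $F_1^{-1}(p_1)$ to $F_2^{-1}(p_2)$, with interior in $X\setminus K$, whose ends correspond under $F_1$ and $F_2$ to outward radial segments.

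Form a complex manifold $Y$ from two copies of $(1+\delta)\B$ and a thin tube around the middle part of $\gamma$, by gluing the ends of the tube to the balls using $F_1$ and $F_2$. It contains two disjoint closed unit balls $\overline\B_1$ and $\overline\B_2$, with $\gamma$ attached orthogonally to both. By construction, a neighborhood of $C_1\cup\gamma\cup C_2$ in $X$ embeds holomorphically in $Y$, and the embedding takes this set into $S=\overline\B_1\cup\gamma\cup\overline\B_2$.

A neighborhood of $S$ in $Y$ has an orientation preserving embedding in $\C^n$ that is a translation near each ball. Since $GL^+(2n,\R)/GL(n,\C)$ is simply connected, this embedding underlies a formal chart which is holomorphic near the balls. By Theorem~\ref{thm:eli}(2) and Lemma~\ref{l:extend}, a neighborhood of $S$ embeds holomorphically in $\C^n$. Hence so does a neighborhood of $C_1\cup\gamma\cup C_2$.
\end{proof}

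\begin{theorem}\label{thm:main}
Every compact connected complex manifold of dimension $n$ is the union of $n+1$ open sets, each biholomorphic to a bounded connected open subset of $\C^n$.
\end{theorem}

\begin{proof}
For $n\geq2$, apply Lemma~\ref{l:join} to the regions of Lemma~\ref{l:drill} and take interiors. For $n=1$, write the surface as the double of a compact connected planar surface, enlarge the two halves slightly, and apply Koebe's theorem.
\end{proof}

\subsection{Sharpness}

\begin{corollary}
If $X$ is a compact complex $n$-manifold with $c_1(X)^n\neq0$, then $\at(X)=n+1$. A compact connected complex surface has $\at(X)=3$ unless its Euler characteristic and signature both vanish.
\end{corollary}

\begin{proof}
The upper bounds follow from Theorem~\ref{thm:cover}. The tangent bundle is trivial over a chart $U$, so $c_1(X)$ lifts to $H^2(X,U)$. If $k$ charts cover $X$, multiplying the $k$ lifts shows that $c_1(X)^k=0$. This proves the first statement.

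Suppose that two charts cover a surface $X$. Then $X$ splits along a hypersurface into two compact pieces which embed in $\C^2$. Their intersection forms vanish, so $\sigma(X)=0$ by Novikov additivity. We also have $2\chi(X)+3\sigma(X)=c_1(X)^2=0$, so $\chi(X)=0$.
\end{proof}

\begin{remark}
Some hypothesis is needed for the lower bound. The Hopf manifold $(\C^n\setminus\{0\})/(z\sim2z)$ is covered by the images of two spherical shells, so its atlas number is $2$ in every dimension.
\end{remark}

\section{Questions}\label{s:questions}

A compact complex $n$-manifold cannot be covered by $n$ Stein open sets, because its canonical bundle has nonzero $n$-th cohomology. So a pseudoconvex version of Theorem~\ref{thm:main} would be sharp for every manifold. The set $\Omega$ in Proposition~\ref{prop:thin} is Stein, but the small sets which surround it need not be.

\begin{question}
Is every compact complex $n$-manifold covered by $n+1$ open sets biholomorphic to pseudoconvex domains in $\C^n$?
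\end{question}

For contractible charts the Lusternik--Schnirelmann category gives a further obstruction. Our charts contain many $n$-cycles, and filling these in would require handles of index $n+1$, to which Theorem~\ref{thm:eli} does not apply.

\begin{question}
Is every simply connected compact complex $n$-manifold covered by $n+1$ open sets biholomorphic to the ball?
\end{question}

With only $n$ charts, the proof of Theorem~\ref{thm:cover} would again need handles of index $n+1$. This suggests that atlas numbers below $n+1$ depend on the complex structure, and not only on the underlying topology.

\begin{question}
Is there a compact complex manifold which is covered by fewer formal charts than charts? What is the atlas number of a complex torus?
\end{question}

\end{document}
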